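\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb T}
\newcommand{\Bx}{\mathcal B}
\newcommand{\g}{\mathbf g}
\newcommand{\s}{\mathbf s}

\begin{document}
\title[Global controllability of compressible Navier--Stokes]{Small-time global exact controllability of the compressible Navier--Stokes equations in a 2d or 3d channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the barotropic compressible Navier--Stokes equations in dimension two or three, either in a channel with slip walls controlled at its two ends, or in a bounded domain controlled on its whole boundary. We prove that every sufficiently regular initial state with positive density, whatever its size, can be driven exactly to any smooth trajectory in any positive time. The controlled solution is strong and its density stays positive. No condition is imposed on the flow of the target. In particular the fluid can be brought to rest, although the system linearized at rest is not null controllable.
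\end{abstract}
\maketitle

\noindent{\bf Key words.} Compressible Navier--Stokes, global exact controllability, slip condition, Runge approximation, effective viscous flux, Carleman estimate.

\noindent{\bf AMS subject classifications.} 76N25, 76N10, 35Q30, 93B05, 93C20.

\section{Introduction}

The subject of this article is the exact boundary controllability of a viscous compressible fluid. We first recall what the linear theory leaves open, and then set up the control problem.

\subsection{Motivation}
In \cite{Mi}, Mitra considers a compressible fluid in a 2D channel of length $d$, controlled at both ends. The fluid slips along the walls, one of which is a damped beam. He proves an observability inequality for the linearization around a uniform flow of speed $\bar u_1>0$ in time $T>d/\bar u_1$, and notes that it is new even for rigid walls. His eventual aim is the local controllability of the non-linear system.

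That programme shares three restrictions with the multi-dimensional results \cite{EGG,Mo,Tao}. The data are close to the target, the target is a constant state with non-zero velocity, and $T$ exceeds the time needed by the target flow to cross the domain. We show that none of them is needed for the non-linear fluid equations. Our walls are rigid; we do not treat the coupling with the beam.

\subsubsection{The non-linear model}
Let $N\in\{2,3\}$. The density $\rho$ and the velocity $u$ solve
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\rho(\partial_tu+u\cdot\nabla u)-Lu+\nabla p(\rho)=0
\end{array}\right.\qquad\text{in }(0,T)\times\Omega,
\end{equation}
where $L=\mu\Delta+(\mu+\mu')\nabla\dv$, with constants $\mu>0$ and $\nu=\mu'+2\mu>0$. We assume $p\in C^1([0,\infty))\cap C^\infty((0,\infty))$, which includes $p=a\rho^\gamma$ with $\gamma\ge1$. We consider two geometries.
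\begin{itemize}
\item[(A)] $\Omega=(0,d)\times(0,1)^{N-1}$, and on the walls $\Gamma=(0,d)\times\partial\big((0,1)^{N-1}\big)$
\begin{equation}\label{slip}
u\cdot n=0,\qquad \big((\nabla u+\nabla u^T)n\big)_{\rm tan}=0 .
\end{equation}
For $N=2$ this is the condition $u\cdot n=\curl u=0$ of \cite{Mi}.
\item[(B)] $\Omega$ is a bounded Lipschitz domain and $\Gamma=\emptyset$.
\end{itemize}
A \emph{strong solution} is a solution of \eqref{NS}--\eqref{slip} such that
\begin{equation}\label{class}
\rho\in L^\infty_tW^{1,4}_x\cap W^{1,\infty}_tL^4_x,\qquad \inf\rho>0,\qquad u\in L^2_tW^{2,4}_x\cap H^1_tL^4_x .
\end{equation}
A \emph{smooth trajectory} is a $C^\infty$ solution $(\bar\rho,\bar u)$ of the equations \eqref{NS}, with $\bar\rho>0$, on $[T_0,T]\times\mathcal O$ for some $T_0<T$ and some neighbourhood $\mathcal O$ of $\overline\Omega$. In case (A) it is required to be invariant under the reflections across the walls, which implies \eqref{slip}.

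\subsubsection{Control problem and extension arguments}\label{ext}
As in \cite{EGG,Mi}, the controls are implicit. They are the trace of $u$ on $\partial\Omega\setminus\Gamma$ and the trace of $\rho$ where the fluid enters.

A dilation of $x$ only changes $\mu$, $\mu'$ and $p$, so in case (B) we may assume $\overline\Omega\subset(0,d)\times(0,1)^{N-1}$. Set
\[
\Lambda=d+11,\quad \Bx=[-\Lambda,\Lambda]\times[0,1]^{N-1},\quad \Omega^+=\Omega+6e_1,\quad \Omega^-=\Omega-(6+d)e_1 .
\]
Reflecting $\Bx$ across its faces gives the torus $\T=(\mathbb R/4\Lambda\mathbb Z)\times(\mathbb R/2\mathbb Z)^{N-1}$. All scalar, vector and matrix fields on $\T$ will be invariant under these reflections, and we describe fields and sets by their restrictions to $\Bx$. Such vector fields have mean zero, so Poincar\'e's inequality holds and $L$ is invertible. When they belong to $H^2$ they satisfy \eqref{slip}.

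We translate the initial data to $\Omega^+$ and the target to $\Omega^-$. We extend both to $\T$, keeping their regularity and the positivity of the densities. The extended target solves \eqref{NS} near $\overline{\Omega^-}$.

We write $\|\cdot\|_q$ for the norm of $L^q(\T)$ and $\langle f\rangle$ for the mean of $f$, and we take $\|f\|_{W^{1,4}}=\|f\|_\infty+\|\nabla f\|_4$. Recall that $H^{3/4}\subset L^4$ and $H^{7/4}\subset W^{1,4}\subset C^{1/4}$, and that $H^{7/4}$ is an algebra. We also set
\[
\mathbb SY=\nu(\dv Y)I+\mu(\nabla Y-\nabla Y^T),\qquad\text{so that}\qquad \dv\mathbb SY=LY .
\]

\subsection{Main result: global exact controllability in arbitrary time}

\begin{thm}\label{main}
Let $N\in\{2,3\}$, let $\Omega$ be as in {\rm(A)} or {\rm(B)}, let $T>0$ and let $(\bar\rho,\bar u)$ be a smooth trajectory. Let $(\rho_0,u_0)\in W^{1,4}(\Omega)\times H^2(\Omega)$ satisfy $\inf\rho_0>0$ and \eqref{slip}. Then there is a strong solution on $(0,T)\times\Omega$ such that
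\[
(\rho,u)(0)=(\rho_0,u_0),\qquad(\rho,u)(T)=(\bar\rho,\bar u)(T)\qquad\text{in }\Omega .
\]
\end{thm}

Constant states are smooth trajectories. In the geometry of \cite{Mi} we therefore obtain the following.

\begin{cor}
In case {\rm(A)}, every initial state as above can be driven exactly to any constant state $(\bar\rho,\bar u_1e_1)$, with $\bar\rho>0$ and $\bar u_1\in\mathbb R$, in any time $T>0$.
\end{cor}

\noindent\emph{Comments on Theorem \ref{main}.}
The linearized equations are not null controllable at rest, nor in short time around a uniform flow \cite{CRR,Ma,BKL}. There is no contradiction, because our controls are large even when the data are close to the target. We give no estimate of their size. The density becomes extremely small in part of the domain, and the proof uses the fact that the viscosities do not vanish with it.

\subsection{Ideas and strategy}
The density is transported and is not smoothed, so we replace all the fluid that initially fills $\Omega$, in the spirit of Coron's return method \cite{Co}. We place in $\Bx$ two bodies of dense fluid separated by a near vacuum, and we slide $\Omega$ from the first to the second in a short time $\tau$. In the frame of the fluid this creates an inertial force of size $\tau^{-2}$, which has to be balanced without acting inside $\Omega$. Three observations make this possible.

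\emph{A vacuum transmits forces.} There the momentum equation is elliptic. By Runge approximation, a force supported in the vacuum can be replaced by a force supported outside $\Omega$, provided the vacuum is connected. It may be arbitrarily thin.

\emph{The dense fluid can be cut.} A small source moving fast stays inside its own cavity, as in the classical Rankine half-body, and leaves a thin vacuum sheet behind. We add a force dipole which dilates the fluid at the stagnation point. This keeps the density bounded independently of the speed.

\emph{A stress that is constant on each piece has its divergence in the vacuum.} Once the fluid is cut into small pieces, such stresses approximate the one that balances the inertial force.

The second body is treated in the same way with time reversed. It arrives in pieces, is stopped, and the cuts are closed. Its density is prescribed at the final time, which leads to a forward--backward problem. We solve it by the Leray--Schauder theorem. A last phase, based on a Carleman estimate, makes the velocity exact. It needs no geometric condition, because the previous phase supplies whatever initial density it requires.

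\subsection{Related bibliography}
For incompressible fluids, global controllability results were obtained in \cite{Co,FI2,CMS}, and local controllability with a damped beam in \cite{BT}. For the compressible Navier--Stokes equations in dimension one, see \cite{Am,EGGP,KSV}, and \cite{ES} for non-constant targets under a condition on their flow.

The closest result is due to Ervedoza, Glass and Guerrero \cite{EGG}. They treat smooth domains in case (B), for data close in $H^2$ to a constant state with $\bar u\ne0$, when $T|\bar u|$ exceeds the thickness of $\Omega$. Their theorem was extended to heat-conducting fluids in \cite{Mo} and to magnetohydrodynamics in \cite{Tao}. Nersisyan \cite{Ne} proved global approximate controllability of the compressible Euler system by a non-localized force. We know of no published exact controllability result for \eqref{NS} with $N\ge2$ and large data.

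Several tools are borrowed. The change of variables of Section \ref{terminal} is that of \cite{EGG}, and the scalar Carleman estimate is that of \cite{FI}. Runge approximation was used to control stationary Stokes flows in \cite{GH}. The density bound uses the effective viscous flux in the commutator form of \cite{Li,De}. The estimate of the material derivative follows \cite{Ho}, and the subtraction of $L^{-1}\nabla p$ follows \cite{SWZ}.

\subsection{Outline}
Section \ref{terminal} treats the last phase. Section \ref{forces} constructs the cuts and the forces. Theorem \ref{main} is proved in Section \ref{proof}. The Appendix contains the proofs of two auxiliary lemmas.

\section{States that can be driven to the target}\label{terminal}

\begin{prop}\label{term}
For $T_1<T$ close enough to $T$ there are $\delta_0,C_0>0$ with the following property. To each $v^\sharp$ with $\|v^\sharp\|_{H^{7/4}}\le\delta_0$ one can associate a function $\rho^\sharp$, a field $u^\sharp$ and a diffeomorphism $\Phi^\sharp$ of $\T$ such that:
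\begin{itemize}
\item[(i)] $\rho^\sharp\ge1/C_0$, $\|\rho^\sharp\|_{W^{1,4}}+\|u^\sharp\|_{H^2}\le C_0$ and $\|\nabla\Phi^\sharp-I\|_{W^{1,4}}\le1/2$. The field $u^\sharp$ lies in a fixed finite-dimensional space of smooth fields. The map $v^\sharp\mapsto(\rho^\sharp,u^\sharp,\Phi^\sharp)\in C^0\times H^2\times W^{2,4}$ is continuous.
\item[(ii)] There is a strong solution on $(T_1,T)\times\Omega^-$ which goes from the state $(\rho^\sharp,u^\sharp+v^\sharp\circ(\Phi^\sharp)^{-1})$ to $(\bar\rho,\bar u)(T)$. Its norms in \eqref{class}, and $1/\rho$, are bounded by $C_0$.
\end{itemize}
\end{prop}

\subsection{Change of variables}
Let $\bar D=\partial_t+\bar u\cdot\nabla$. Given a field $v$, let $\xi=\mathcal Mv$ solve $\bar D\xi=v$, $\xi(T)=0$. Put $\Phi={\rm id}+\xi$ and define $(\rho,u)$ by
\begin{equation}\label{change}
\rho\circ\Phi=\bar\rho/\det\nabla\Phi,\qquad u\circ\Phi=\bar u+v .
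\end{equation}
Since $\bar D\Phi=u\circ\Phi$, the map $\Phi$ sends the trajectories of $\bar u$ to those of $u$. Hence the continuity equation for the target implies the one for $(\rho,u)$. By Piola's identity the momentum equation becomes
\[
\bar\rho\bar D(\bar u+v)=\dv\big[\big((\mathbb Su-p(\rho)I)\circ\Phi\big)\,{\rm cof}\,\nabla\Phi\big],\qquad(\nabla u)\circ\Phi=\nabla(\bar u+v)(\nabla\Phi)^{-1}.
\]
Subtracting the equation of the target, we get
\begin{equation}\label{veq}
\mathcal Lv:=\mathcal Pv-\mathcal A\mathcal Mv=\mathcal N(v):=\dv\big(\mathcal N_1(\nabla\xi)\nabla v+\mathcal N_2(\nabla\xi)\big).
\end{equation}
Here $\mathcal P=\bar\rho\bar D-L$, and $\mathcal A$ is a second order operator in $x$ with smooth coefficients. The functions $\mathcal N_1=O(|\nabla\xi|)$ and $\mathcal N_2=O(|\nabla\xi|^2)$ are smooth in $(t,x,\nabla\xi)$. We shall solve \eqref{veq} in the slab $S=\{|x_1|<\Lambda-4\}$, which contains $\overline{\Omega^-}$. Let also $S_0=\{|x_1|<\Lambda-1\}$.

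\subsection{A Carleman estimate for the adjoint of $\mathcal L$}
On $(T_0,T)\times\Bx$ define
\[
\theta=\frac1{(t-T_0)(T-t)},\quad\alpha=s\big(e^{4\lambda\Lambda}-e^{\lambda(x_1+2\Lambda)}\big),\quad|f|_k=\|\theta^ke^{-\theta\alpha}f\|_{L^2_{t,x}} .
\]
Let $c$ be a smooth positive function. The Carleman estimate of Fursikov and Imanuvilov \cite[Chapter I]{FI}, for compactly supported functions, states that for $\lambda$ large and then $s$ large,
\begin{equation}\label{FI}
\sum_{j\le2}|\nabla^j\phi|_{k+\frac32-j}\le C\,|\bar D\phi+c\Delta\phi|_k
\end{equation}
with $k=0$, for all $\phi\in C_c^\infty((T_0,T)\times S_0)$ periodic in $x_2,\dots,x_N$. We fix $\lambda$ and $s$ so that this holds for $c=\mu/\bar\rho$ and $c=\nu/\bar\rho$, and so that $\max\alpha<2\min\alpha$. We then fix $a$ and $a_0$ with $\frac12\max\alpha<a<a_0<\min\alpha$.

We work on $(T_2,T)$ with $T_2$ close to $T$. There $\theta$ is as large as we wish and $\theta'$ is comparable to $\theta^2$. Applying \eqref{FI} to $\theta^k\phi$, we see that it also holds there for $k=\pm\frac12$.

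\begin{lem}\label{carl}
If $T_2$ is close enough to $T$, every field $\phi\in C_c^\infty((T_2,T)\times S_0)$ satisfies $\|e^{-2a\theta}\phi\|_{L^2L^2}\le C\|e^{-a_0\theta}\mathcal L^*\phi\|_{L^2H^1}$.
\end{lem}

\begin{proof}
Let $f=\bar D\phi+\bar\rho^{-1}L\phi$ and $\phi'=(\dv\phi,\curl\phi)$. Since $|L\phi|\le C|\nabla\phi'|$, each component of $\phi'$ satisfies $|\bar D\phi'+c\Delta\phi'|\le C(|\nabla f|+|\nabla\phi'|+|\nabla\phi|)$. By \eqref{FI},
\[
|\nabla\phi'|_{1/2}+|\nabla^2\phi'|_{-1/2}\le C(|\nabla f|_0+|\nabla\phi|_0).
\]
Next, $\bar D\phi+\mu\bar\rho^{-1}\Delta\phi=f-(\nu-\mu)\bar\rho^{-1}\nabla\dv\phi$. We apply \eqref{FI} to this equation with $k=\frac12$, and to its gradient with $k=-\frac12$. After absorbing lower order terms,
\begin{equation}\label{lame}
\sum_{j\le3}|\nabla^j\phi|_{2-j}\le C(|f|_{1/2}+|\nabla f|_0).
\end{equation}
Now $\mathcal L^*\phi=-\bar\rho f+c_0\phi-\pi$, where $c_0$ is smooth and
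\[
-\bar D\pi-\pi\dv\bar u=\mathcal A^*\phi,\qquad\pi(T_2)=0 .
\]
The field $\pi$ is supported in $|x_1|<\Lambda$. The weight $\varpi=\theta^{-1}e^{-2\theta\alpha}$ satisfies $-\bar D\varpi\ge C^{-1}\theta^2\varpi$. Multiplying the equation by $\varpi\pi$ and its gradient by $\varpi\nabla\pi$, we obtain
\[
|\pi|_{1/2}+|\nabla\pi|_{1/2}\le C\sum_{j\le3}|\nabla^j\phi|_{-3/2}.
\]
So the contributions of $\pi$ and of $c_0\phi$ are absorbed by the left side of \eqref{lame}. Thus $|\phi|_2\le C(|\mathcal L^*\phi|_{1/2}+|\nabla\mathcal L^*\phi|_0)$, and the lemma follows.
\end{proof}

Fix $T_1\in(T_2,T)$, and define on $(T_1,T)\times\T$ the Hilbert spaces
\[
\mathbb V=\{v:\ e^{a\theta}v\in L^2H^{11/4}\cap H^1H^{3/4}\},\qquad\mathbb G=\{G:\ e^{2a\theta}G\in L^2H^{3/4}\}.
\]

\begin{lem}\label{rinv}
If $T_2$ is close enough to $T$, there is a bounded linear map $\mathcal G:\mathbb G\to\mathbb V$ such that $\mathcal L\mathcal GG=G$ in $(T_1,T)\times S$.
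\end{lem}

\begin{proof}
Extend $G$ by zero to $(T_2,T)$. Lemma \ref{carl} and the Riesz theorem give a solution of $\mathcal Lv=G$ in $(T_2,T)\times S_0$, linear in $G$, with $\|e^{a_0\theta}v\|_{L^2H^{-1}}\le C\|G\|_{\mathbb G}$. We improve its regularity.

Let $\chi$ be a cut-off with $\bar D\chi=0$, supported in $S_0$ and equal to $1$ near $\overline S$. It commutes with $\mathcal M$. Let $m=\kappa(t)e^{a'\theta}$, where $a\le a'\le a_0$ and $\kappa$ is non-decreasing, zero near $T_2$ and equal to $1$ near $[T_1,T]$. Then $\tilde v=m\chi v$ solves, on the whole torus,
\[
\mathcal P\tilde v-\mathcal A\,m\mathcal Mm^{-1}\tilde v=\tilde G:=m\chi G+m'\chi\bar\rho v-m[L,\chi]v-m[\mathcal A,\chi]\mathcal Mv .
\]
Since $m$ is non-decreasing, the operator $m\mathcal Mm^{-1}$ has norm $O(T-T_2)$ on $L^2H^k$ for $|k|\le3$. The solution operator $\mathcal P^{-1}$, with zero initial data, is bounded from $L^2H^{k-2}$ to $L^2H^k$ uniformly in $T_2$. Hence $I-\mathcal P^{-1}\mathcal Am\mathcal Mm^{-1}$ is inverted on all these spaces by the same Neumann series. So $\tilde G\in L^2H^{k-2}$ implies $\tilde v\in L^2H^k$.

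Suppose that $\tilde v\in L^2H^k$ for one choice of $(\chi,\kappa,a')$. Take a second choice with a smaller $a'$ and with cut-offs supported where the first ones equal $1$. For this choice $\tilde G\in L^2H^{\min(k-1,3/4)}$. Starting from $k=-1$, four such steps lead to $k=11/4$ with $a'=a$. The equation then bounds $\partial_t\tilde v$ in $L^2H^{3/4}$. We set $\mathcal GG=\chi v$ with the last cut-off.
\end{proof}

\subsection{Proof of Proposition \ref{term}}
For $v\in\mathbb V$ put $\gamma v=(v-\xi\cdot\nabla\bar u)(T_1)\in H^{7/4}$. Given $y\in H^{7/4}$, let $\mathcal Pv^0=0$ with $v^0(T_1)=y$. Let $\kappa(t)$ equal $1$ near $T_1$ and $0$ near $T$. The bound $\|v^0(t)\|_{H^3}\le C(t-T_1)^{-5/8}\|y\|_{H^{7/4}}$ is integrable in time, so $\mathcal M(\kappa v^0)$ is bounded in $L^\infty H^3\cap H^1H^2$. It also vanishes near $T$. Therefore the map
\[
y\longmapsto\mathcal L(\kappa v^0)=\kappa'\bar\rho v^0-\mathcal A\mathcal M(\kappa v^0)\in\mathbb G
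\]
is compact. The field $\mathcal Ey=\kappa v^0-\mathcal G\mathcal L(\kappa v^0)$ satisfies $\mathcal L\mathcal Ey=0$ in $S$, and $\gamma\mathcal E-I$ is compact on $H^{7/4}$. So the range of $\gamma\mathcal E$ is closed and has a finite-dimensional complement $E$, which by density we may take to consist of smooth fields.

Near $0\in\mathbb V\times E$, consider the map
\[
(v,e)\longmapsto\Big((\mathcal Lv-\mathcal N(v))|_S,\ (\bar u+v)(T_1)-(\bar u(T_1)+e)\circ\Phi(T_1)\Big)\in\mathbb G|_S\times H^{7/4}.
\]
Since $\theta$ increases, $\|e^{a\theta}\nabla\xi\|_{L^\infty H^{7/4}}\le C\|v\|_{\mathbb V}$. As $\mathcal N$ is at least quadratic and $H^{7/4}$ is an algebra, the map is $C^1$. Its differential at $0$ is $(v,e)\mapsto(\mathcal Lv|_S,\gamma v-e)$. This is onto, by Lemma \ref{rinv} and the choice of $E$. Hence the map has a local $C^1$ right inverse which vanishes at $0$. Let $(v,e)$ be its value at $(0,v^\sharp)$.

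Define $(\rho,u)$ by \eqref{change}, and set $\rho^\sharp=\rho(T_1)$, $u^\sharp=\bar u(T_1)+e$ and $\Phi^\sharp=\Phi(T_1)$. If $\delta_0$ is small, $\Phi(t)^{-1}(\Omega^-)$ lies in the part of $S$ where the target is a solution. So $(\rho,u)$ solves \eqref{NS} in $\Omega^-$. We have $u(T_1)=u^\sharp+v^\sharp\circ(\Phi^\sharp)^{-1}$ and $v(T)=\xi(T)=0$. The stated bounds follow from $H^{3/4}\subset L^4$. \qed

\section{Moving sources and forces supported in the vacuum}\label{forces}

\subsection{The moving frame and the parameters}
Increase $C_0$ so that $\rho_0\ge1/C_0$ and $\|\rho_0\|_{W^{1,4}}+\|u_0\|_{H^2}\le C_0$ on $\T$, and put $M=e^3C_0$. The other parameters are chosen in the order
\begin{equation}\label{order}
R,\ \tau,\ A_1,\ h,\ h_1,\ \delta,\ K,\ \ell,\ A_2,\ B,\ \varepsilon,\ \iota,\ B' .
\end{equation}
Capital letters are large and the others are small. From now on $C$ is independent of all of them. The constants $C_R$, $C_\tau$, $C_K$, $C_\ell$ depend only on the parameters up to the one indicated. We always assume $(R+1)\tau\le1/4$.

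Set $t_1=\tau/4$, $t_2=3\tau/4$ and $b(t)=b_0(t/\tau)$. Here $b_0$ is a fixed smooth non-increasing function, equal to $6$ near $0$ and to $-6-d$ near $1$, with
\[
\supp b_0''\subset(\tfrac14,\tfrac13)\cup(\tfrac23,\tfrac34),\qquad b_0(\tfrac13)\ge5,\qquad b_0(\tfrac23)\le-5-d .
\]
At time $t$ the physical domain is $\Omega+b(t)e_1$. It lies in the window $\mathcal W(t)=\{b(t)\le x_1\le b(t)+d\}$. The inertial force is $\rho\g$, where $\g=b''(t)\chi_0(x_1)e_1$ and $\chi_0\in C_c^\infty(-\Lambda,\Lambda)$ equals $1$ for $|x_1|\le d+6$. We call \emph{mirror} the map $(t,x_1)\mapsto(\tau-t,-x_1)$.

\subsection{Construction of the cuts}
Let $Q=[4,d+8]\times[0,1]^{N-1}$ and $Q'=[4,d+8]\times[h_1,1-h_1]^{N-1}$, with $h_1\le1/100$. Consider the hyperplanes $\{x_i=cx_1+c'\}$ with $i\ge2$ and $0<cx_1+c'<1$ for $0\le x_1\le\Lambda$. Any two distinct points $x\in Q'$ and $x'\in Q$ are strictly separated by one of them. By compactness there are finitely many such hyperplanes $P_1,\dots,P_n$, and $0<\eta\le h_1/(3n)$, such that
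\begin{equation}\label{sep}
\begin{gathered}
x\in Q',\ x'\in Q,\ |x-x'|\ge h_1\\
\Longrightarrow\quad l_j(x)l_j(x')<0\ \text{ and }\ |l_j(x)|,|l_j(x')|>\eta\quad\text{for some }j .
\end{gathered}
\end{equation}
Here $l_j$ is the signed distance to $P_j$, positive above $P_j$. We include in the family the hyperplanes $x_i=h_1/2$ and $x_i=1-h_1/2$.

For a given $j$, write $\bar x=(x_1,x_i)$, so that $P_j$ is a line in the $\bar x$-plane. Let $e^j$ be its unit direction with positive first component. A point $\gamma_j(t)$ moves on this line with velocity $Ke^j$. During a time interval $I_j$ its first coordinate goes from $2-j/n$ to $d+10-j/n$. The intervals $I_1,\dots,I_n$ follow one another with gaps of length $1/K$. They lie in $(t_1-\tau_1,t_1)$, where $\tau_1=O(1/K)$, and we take $K$ so large that $(R+1)\tau_1\le\eta$ and $\tau_1<t_1$. Let $0\le\kappa_j\le1$ be smooth, equal to $1$ on $I_j$ and supported within $\ell/K$ of $I_j$, with $|\kappa_j'|\le2K/\ell$.

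Fix a smooth radial function $\Psi$ on $\mathbb R^2$ with $\Delta\Psi\ge0$ and $\Psi(y)=2\log|y|$ for $|y|\ge1/2$. With $y_j=(\bar x-\gamma_j(t))/\ell$, define
\[
w_j=\nu\kappa_j\frac K\ell\,L^{-1}\dv\big[(\Delta\Psi)(y_j)\,(I-\delta\,e^j\otimes e^j)\big].
\]
Let $w^+=\sum_jw_j$. Let $w^-$ be the field whose trajectories are the mirror images of those of $w^+$, and set $w=w^++w^-$.

The field $w_j$ depends only on $(t,\bar x)$. The periodic Green matrix of the planar Lam\'e operator differs from the fundamental solution by a function that is smooth near the origin. Hence, in $\Bx$,
\begin{equation}\label{profile}
w_j=\kappa_jK\big[\nabla\Psi(y_j)+\delta Z_j(y_j)+\ell\,w_j'\big],\qquad\dv Z_j=-(e^j\cdot\nabla)^2\Psi,
\end{equation}
where $|\nabla^kZ_j(y)|\le C(1+|y|)^{-1-k}$ for $k\le1$, and $\|w_j'\|_{C^1_{t,x}}\le C_K$.

Put $\Upsilon=(1+|y_j|)^{-1}$ for $t\in\supp\kappa_j$. Define $\Upsilon$ by mirror symmetry when $w^-$ is active, and set $\Upsilon=0$ at all other times. Let $I^s$ be the set of times at which a source is being switched on or off, so that $|I^s|\le C_K\ell$. With $\Upsilon_1=\ell^{-1}(\Upsilon^2+1_{I^s}\Upsilon)$, formula \eqref{profile} gives
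\[
|w|\le C_K\Upsilon,\qquad|\nabla w|\le C_K\ell^{-1}\Upsilon^2,\qquad|\partial_tw|\le C_K\Upsilon_1 .
\]
For small $\ell$ we deduce
\begin{gather}
\|w\|_4+\|\nabla w\|_{6/5}\le1,\quad\|\Upsilon_1\|_{L^\infty L^2}\le C_K|\log\ell|,\quad\|\Upsilon_1\|_{L^2L^{6/5}}\le C_K\ell^{1/2},\label{w1}\\
\int_\T\Big(\frac{|w(x)-w(x')|}{|x-x'|^N}+\frac{\Upsilon_1(x')}{|x-x'|^{N-1}}\Big)dx'\le C_K|\log\ell|\,\big(\Upsilon(x)+1_{I^s}\big).\label{w2}
\end{gather}
To check \eqref{w2}, first integrate out the third variable if $N=3$. Put $\varrho=\ell/\Upsilon$. Where $|\bar x-\bar x'|\le\varrho(x)/2$, use $\varrho(x')\simeq\varrho(x)$ and the bound on $\nabla w$. Elsewhere use $|\bar x-\bar x'|\ge\varrho(x')/3$ and $\int\varrho^{-2}\le C|\log\ell|$.

Let $[v]=\|v\|_{LL}+\|\dv v\|_\infty$, where $LL$ is the space of log-Lipschitz fields. Let $v$ be a continuous field with $|v|\le R$ and $\int_0^\tau[v]<\infty$. Then $\hat u=w+v$ has a flow $X(t,t',\cdot)$ of homeomorphisms of $\Bx$. We write $D=\partial_t+\hat u\cdot\nabla$. The two bodies of dense fluid are
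\[
F^+(t)=X(t,0,\{x_1\ge3\}),\qquad F^-(t)=X(t,\tau,\{x_1\le-3\}),\qquad F=F^+\cup F^- .
\]

\begin{lem}\label{kin}
Let $\delta$ be small, $K$ large and $\ell$ small, in this order. For every such $v$, every trajectory $X(t)$ in $F^+$ has the following properties.
\begin{itemize}
\item[(i)] $X_1\ge2/3$ on $[0,\tau]$, and $X_1>\gamma_{j,1}$ at the beginning of $I_j$. If $X_1(t_1)\le d+8$, then $X_1<\gamma_{j,1}$ at the end of $I_j$.
\item[(ii)] $|y_j|>1$ during $I_j$.
\item[(iii)] With $\Theta(t)=\int_0^t\Upsilon(t',X(t'))\,dt'$,
\[
\int_0^t\dv w(t',X(t'))\,dt'\ge\frac{\Theta(t)^2}{C_K\ell}-1 .
\]
\end{itemize}
The mirror statements hold for $F^-$.
\end{lem}

\begin{proof}
(i) For small $\ell$ we have $|\hat u|\le R+1$ at distance at least $\eta$ from the active source. So during $(t_1-\tau_1,t_1)$ no trajectory crosses a slab of width $2\eta$ which stays that far from the active sources. Each switching moves a trajectory by $O(\ell)$.

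Before the first source starts, $X_1\ge11/4$. The sources preceding the $j$-th stay in $x_1\ge2-(j-1)/n-\ell$. Hence $X_1\ge\gamma_{j,1}+1/(2n)$ at the beginning of $I_j$. In the same way $X_1\ge1-4\eta$ up to time $t_1$, and afterwards $X$ moves by at most $1/4$. Finally, the sources following the $j$-th stay in $x_1\le d+10-(j+1)/n+\ell$. If $X_1\ge d+10-j/n$ at the end of $I_j$, it follows that $X_1(t_1)>d+8$.

(ii) Write $y=y_j$, $e=e^j$ and $\phi(y)=2\log|y|-e\cdot y$. Take $K\ge R/\delta$. By \eqref{profile}, during $I_j$ and as long as $|y|\ge1$,
\[
\frac\ell K\,\dot y=\nabla\phi(y)+\mathfrak r,\qquad|\mathfrak r|\le C\delta .
\]
On $|y|=1$ we have $y\cdot\nabla\phi\ge1$, so this circle is never reached.

(iii) During $I_j$ we have, along the trajectory,
\[
\dv w=\delta\frac K\ell\,\mathfrak m(y)+O(C_K\ell),\qquad\mathfrak m(y)=\frac{4(e\cdot y)^2-2|y|^2}{|y|^4}.
\]
The only critical point of $\phi$ is $2e$, and $\mathfrak m\ge1/4$ on a fixed neighbourhood of it. In the rest of $\{|y|\ge1\}$, $|\nabla\phi|$ is bounded below, $1+\phi^2\le C|y|^2$ and $|\mathfrak m|\le2|y|^{-2}$. Moreover $\nabla\phi\cdot(\nabla\phi+\mathfrak r)\ge\frac12|\nabla\phi|^2-C\delta^2$. So for a large absolute constant $C_1$ and small $\delta$,
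\[
\mathfrak m(y)+C_1\frac\ell K\frac d{dt}\arctan\phi(y)\ge\frac1{C|y|^2}.
\]
On any subinterval of $I_j$ this gives
\[
\int\dv w\ge\frac{\delta K}{C\ell}\int\Upsilon^2-\pi C_1\delta-C_K\ell .
\]
Since $\Delta\Psi\ge0$, each switching contributes at least $-C\delta-C_K\ell$ to $\int\dv w$. By (i), the field $w^-$ contributes $O(C_K\ell)$. These two kinds of times contribute at most $C_K\ell$ to $\Theta$. We take $n\delta$ small, add up, and apply the Cauchy--Schwarz inequality.
\end{proof}

By (i), $F(t)$ does not meet the closure of $\omega=\{|x_1|<1/2\}$. Also, $\Bx\setminus F(t)$ is connected. Indeed $\Bx\setminus F^+(t)$ is path-connected, and a path in it that starts in $x_1>0$ reaches $x_1=0$ before it can meet $F^-(t)$. The other side is symmetric. So the next lemma, proved in the Appendix, applies to $F$.

\begin{lem}\label{runge}
Let $F\subset[0,\tau]\times\Bx$ be compact, and assume that each $\Bx\setminus F(t)$ is connected and contains $\overline\omega$. Let $I\subset(0,\tau)$ be open, and let $f$ be smooth with compact support in $(I\times\Bx)\setminus F$. Then there are smooth fields $z,z'$, compactly supported in $I\times\Bx$, such that $z=0$ near $F$, $L(z+z')=f$ outside $\omega$, and $\|z'\|_{C^2_{t,x}}$ is as small as we wish.
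\end{lem}

\subsection{Balancing the inertial force}
For $k=1,2,3$ let $0\le\chi_k^\pm\le1$ be smooth functions of $x_1$, equal to $0$ for $\pm x_1\le k+2$ and to $1$ for $\pm x_1\ge k+3$. Given $v$ as above and two functions $\rho_a,\rho_b$, let $\rho^\pm$ solve the continuity equation with velocity $\hat u$ and with
\[
\rho^+(0)=\chi_1^+\rho_a,\qquad\rho^-(\tau)=\chi_1^-\rho_b .
\]
They are supported in $F^\pm$. Put $\rho^h=\rho^++\rho^-$.

Let $\mathcal K$ be the set of triples $(v,\rho_a,\rho_b)$ such that $\rho_a,\rho_b\ge1/C_0$ have $W^{1,4}$ norms at most $C_0$, and
\begin{equation}\label{K}
\|v\|_{L^\infty W^{1,4}}\le R,\quad\int_{t_1}^{t_2}[v]\le A_1,\quad\int_0^\tau\big([v]+\|\partial_tv\|_2^2\big)\le A_2,\quad\|\rho^h\|_{L^\infty}\le M .
\end{equation}
We give $\mathcal K$ the topology of uniform convergence. By Osgood's lemma the flow depends continuously on $v$, so $\rho^h$ depends weakly continuously on the triple. By the Arzel\`a--Ascoli theorem, $\mathcal K$ is compact.

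Call a matrix field \emph{special} if it is the sum of $\sigma I$, with $\sigma$ scalar, and of a skew-symmetric field. For a special field $\Sigma$,
\begin{equation}\label{special}
\Delta^{-1}\dv\dv\Sigma=\sigma-\langle\sigma\rangle .
\end{equation}
The special field $\Sigma^*=\mathbb SL^{-1}(\rho^h\g)$, with scalar part $\sigma^*$, satisfies $\dv\Sigma^*=\rho^h\g$. It depends continuously on the triple, in the uniform norm. The kernel of $\mathbb SL^{-1}$ is $O(|x|^{1-N})$ and its gradient is $O(|x|^{-N})$. Therefore
\begin{equation}\label{star}
|\Sigma^*|\le C_2|b''|,\qquad\|\Sigma^*(t)\|_{C^{1/2}}\le C_\tau,\qquad|D\Sigma^*|\le C_\tau .
\end{equation}
For the last bound, write the convolution in Lagrangian variables and differentiate along a trajectory. The gradient of the kernel is then multiplied by $\hat u(x)-\hat u(x')$. This difference is at most $CR|x-x'|^{1/4}$, because $w=0$ on $(t_1,t_2)$.

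A trajectory in $F^+$ is \emph{slow} if $|X(t)-X(t_1)|\le\eta$ on $[t_1-\tau_1,t_1]$. Slow trajectories in $F^-$ are defined by mirror symmetry.

\begin{prop}\label{select}
There is a constant $\overline C_\tau$, depending only on the parameters up to $\tau$, such that the following holds when $h_1$ is small and $\delta,K,\ell$ are as in Lemma \ref{kin}. To each element of $\mathcal K$ one can associate a special field $\Sigma$ and a vector field $z$, both smooth and compactly supported in $(0,\tau)$, such that:
\begin{itemize}
\item[(a)] $\dv\Sigma+L(w+z)=0$ in $\mathcal W$, and $z=0$ near $F$;
\item[(b)] $\|\Sigma\|_{L^\infty}+\|D\Sigma\|_{L^\infty L^4}<\overline C_\tau$ and $\|\Sigma-\Sigma^*\|_{L^\infty L^4}<h$;
\item[(c)] $|\sigma|<h$ for $t\notin(t_1,t_2)$, and $\pm(\sigma-\sigma^*)>-h$ on the slow trajectories of $F^\pm$.
\end{itemize}
The pair $(\Sigma,z)$ depends continuously on the element of $\mathcal K$, and stays in the convex hull of finitely many fixed pairs.
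\end{prop}

\begin{proof}
The conditions are convex in $(\Sigma,z)$. For a fixed pair they are open in $\mathcal K$; for (c), note that a limit of slow trajectories is slow. By a partition of unity on $\mathcal K$, it is enough to construct a pair for one element. We describe the construction for $F^+$, and we label trajectories by their positions at time $t_1$.

\emph{Step 1. The pieces.} Let $x\in F^+(t_1)\cap Q$. By Lemma \ref{kin}, the vector $y_j$ does not vanish during $I_j$. Its first component is positive at the beginning and negative at the end. Follow its argument continuously, starting in $(-\pi/2,\pi/2)$. The final value is not zero and depends continuously on $x$. Hence its sign $s_j(x)$ is locally constant. If the trajectory stays strictly on one side of $P_j$ during $I_j$, then $s_j(x)$ is the sign of $l_j$ on that side.

These signs split $F^+(t_1)\cap Q$ into disjoint compact sets $F_\s$, indexed by $\s\in\{\pm1\}^n$. The slow points of $F_\s$ belong to
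\[
Q_\s=\{x\in Q:\ s_jl_j(x)\ge-\eta\text{ for all }j\}.
\]
Call $\s$ \emph{inner} if $Q_\s$ contains a point $x_\s\in Q'$. In that case $Q_\s$ lies within distance $h_1$ of $x_\s$, by \eqref{sep}. Moreover $F_\s$ does not meet the walls. Indeed, a trajectory on the wall $x_i=0$ stays there, hence below the hyperplane $x_i=h_1/2$, so its label is not inner. The wall $x_i=1$ is similar.

\emph{Step 2. A stress constant on each piece.} Set
\[
\Sigma_\s(t)=\Sigma^*(t,X(t,t_1,x_\s))\ \text{ if $\s$ is inner},\qquad\Sigma_\s(t)=C_2|b''(t)|\,I\ \text{ otherwise}.
\]
Choose continuous cut-offs $0\le\varphi_\s\le1$, equal to $1$ near $F_\s$, with disjoint supports close to $F_\s$. For inner $\s$ we keep the support away from the walls. For $t_1\le t\le\tau/2$ define, with $X=X(t,t_1,x)$,
\[
\Sigma^0(t,X)=\sum_\s\varphi_\s(x)\Sigma_\s(t)+\Big(1-\sum_\s\varphi_\s(x)\Big)\Sigma^*(t,X).
\]
On $[\tau/2,t_2]$ use the mirror construction for $F^-$, with $-C_2|b''|I$ on the pieces that are not inner. At other times set $\Sigma^0=0$. This field is special and extends continuously to $\T$. It vanishes outside $\supp b''$, and $|\Sigma^0|+|D\Sigma^0|\le C_\tau$ by \eqref{star}. A point of $F^+(t)\cap\mathcal W(t)$ with $t_1\le t\le\tau/3$ comes from $Q$. Hence $\nabla\Sigma^0=0$ near $F\cap\mathcal W$.

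On $[t_1,t_2]$ the flow has a modulus of continuity that depends only on $A_1$, and it multiplies volumes by at most $e^{A_1}$. So on the slow trajectories of inner pieces, $|\Sigma^0-\Sigma^*|$ tends to $0$ with $h_1$, at a rate depending only on $\tau$ and $A_1$. On the other pieces of $F^+$ we have $\sigma^0\ge\sigma^*$. The slow points form a compact set. Therefore $\Sigma^0$ satisfies (c), if $h_1$ is small and the supports of the $\varphi_\s$ are close enough to the $F_\s$.

A point of $F^+(t_1)\cap Q'$ at distance more than $2\eta$ from all the $P_j$ is slow, and so lies in an inner piece. The remaining points of $\bigcup\supp\varphi_\s$ have measure at most $C(h_1+n\eta)\le Ch_1$, again if the supports are close enough. Their contribution to $\|\Sigma^0-\Sigma^*\|_4$ is at most $C_\tau(e^{A_1}h_1)^{1/4}$. Thus $\Sigma^0$ satisfies (b) for small $h_1$.

\emph{Step 3. Smoothing and Runge approximation.} Let $\Sigma^1$ be obtained by mollifying $\Sigma^0$ slightly in $x$, and then much more slightly in $t$. For a spatial mollifier $J$ one has the commutator bound $\|[v\cdot\nabla,J]\Sigma^0\|_4\le C\|\nabla v\|_4\|\Sigma^0\|_\infty$, see \cite{DL}. So $\Sigma^1$ satisfies (b) and (c) for a suitable $\overline C_\tau$, and $\nabla\Sigma^1=0$ near $F\cap\mathcal W$.

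The field $Lw_j$ is supported in $|y_j|\le1/2$, and the switchings take place outside $\mathcal W$. By Lemma \ref{kin}(ii), $\dv\Sigma^1+Lw$ therefore vanishes near $F\cap\mathcal W$. It is supported in the times $I=(0,\tau/3)\cup(2\tau/3,\tau)$, at which $\mathcal W$ does not meet $\overline\omega$. Multiply $-(\dv\Sigma^1+Lw)$ by a cut-off equal to $1$ on $\mathcal W$ and supported close to $\mathcal W$. The product $f$ vanishes near $F$. Take $z,z'$ from Lemma \ref{runge} with $z'$ small, and set $\Sigma=\Sigma^1+\mathbb Sz'$.
\end{proof}

\section{Global exact controllability of the system \eqref{NS}}\label{proof}

We need a parabolic estimate which uses neither a lower bound nor any regularity of the density. It is proved in the Appendix.

\begin{lem}\label{par}
Let $\tau\le1$ and let $\rho,u\in C^1([0,\tau];C^\infty)$ satisfy
\[
\partial_t\rho+\dv(\rho u)=0,\qquad0<\rho\le M',\qquad\|\sqrt\rho\,u\|_{L^\infty L^4}\le M' .
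\]
Let $q\in C^1([0,\tau];C^\infty)$ solve $\rho\partial_tq-Lq=\rho f$, and put $\mathsf F=\|\sqrt\rho f\|_{L^\infty L^2}$. Then
\begin{equation}\label{p1}
\|q(t)-q(0)\|_{H^{7/4}}\le C(M')\,t^{1/8}\big(\|(\rho^{-1/2}Lq)(0)\|_2+\mathsf F\big).
\end{equation}
If $q(0)=0$, then
\begin{equation}\label{p2}
\begin{gathered}
\|\sqrt\rho\,q\|_{L^\infty L^2}\le C(M')\|\rho f\|_{L^2H^{-1}},\\
\|q\|_{L^\infty H^{7/4}}\le C(M')\|\sqrt\rho\,q\|_{L^\infty L^2}^{1/8}\,\mathsf F^{7/8}.
\end{gathered}
\end{equation}
\end{lem}

\subsection{The fixed point map}
Let $J$ be a radial, non-negative mollifier in $x$ of radius $\iota$. Let
\[
(v,v^\sharp)\in\mathcal X=C^1([0,\tau];W^{2,4})\times H^{7/4},\qquad\|v^\sharp\|_{H^{7/4}}\le\delta_0 .
\]
Take $(\rho^\sharp,u^\sharp,\Phi^\sharp)$ from Proposition \ref{term}. We use the notation of Section \ref{forces} for the triple $(Jv,J\rho_0,J\rho^\sharp)$, so that now $\hat u=w+Jv$. Let $\mathcal U\subset\mathcal X$ be the bounded open set on which $v$ and $\rho^h$ satisfy the four inequalities \eqref{K} strictly, and
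\begin{equation}\label{U}
\|v^\sharp\|_{H^{7/4}}<\delta_0,\qquad\|v\|_{L^2W^{2,4}}<B,\qquad\|v\|_{C^1W^{2,4}}<B' .
\end{equation}
For $v=0$, Lemma \ref{kin}(iii) gives $\rho^h\le eC_0$. Hence $0\in\mathcal U$.

On $\overline{\mathcal U}$ the triple belongs to $\mathcal K$. Take $(\Sigma,z)$ from Proposition \ref{select} and set $u=\hat u+z$. We fill the vacuum with a light gas of density $\rho^l=\varepsilon\varrho_1\varrho_2$, where
\[
\partial_t\varrho_1+\dv(\varrho_1u)=0,\quad\varrho_1(0)=1-\chi_1^+,\qquad\partial_t\varrho_2+u\cdot\nabla\varrho_2=0,\quad\varrho_2(\tau)=1-\chi_1^- .
\]
Since $z=0$ on $F$, the total density $\rho=\rho^h+\rho^l$ is positive and solves the continuity equation with velocity $u$. Moreover
\begin{equation}\label{ends}
\rho(0)=J\rho_0\ \text{ for }x_1\ge4,\qquad\rho(\tau)=J\rho^\sharp\ \text{ for }x_1\le-4 .
\end{equation}

Put $\zeta=L^{-1}\nabla p(\rho)$. To obtain an initial velocity compatible with the near vacuum, let the vector field $m$ solve
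\[
\partial_tm+\dv(m\otimes\hat u)=0,\qquad m(\tau)=L\big(\chi_2^-(u^\sharp-\zeta(\tau))\big).
\]
Let $V$ be the solution on $\T$ of the linear parabolic problem
\begin{equation}\label{V}
\left\{\begin{array}{l}
\rho(\partial_t+u\cdot\nabla)(V+w+z)-LV+\nabla p(\rho)+\dv\Sigma=\rho\g,\\[1mm]
V(0)=\chi_2^+Ju_0+(1-\chi_2^+)\big(\zeta(0)+L^{-1}m(0)\big).
\end{array}\right.
\end{equation}
We define
\[
\mathcal T(v,v^\sharp)=\big(V,\ [\chi_3^-(V(\tau)-u^\sharp)]\circ\Phi^\sharp\big).
\]
For fixed $\varepsilon$ and $\iota$, the coefficients of \eqref{V} are bounded in $C^1([0,\tau];C^\infty)$, and $\rho$ is bounded below. So $V$ is bounded in $C^2([0,\tau];C^\infty)$, and the second component of $\mathcal T$ is bounded in $H^2$. Hence $\mathcal T:\overline{\mathcal U}\to\mathcal X$ is continuous and compact. The bound on $V$ in $C^1W^{2,4}$ does not involve $B'$, and we take $B'$ larger than it.

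\subsection{A priori estimates}

\begin{prop}\label{apriori}
For every sufficiently small $\tau$, the parameters \eqref{order} up to $\varepsilon$ can be chosen so that the following holds for all small $\iota$. If $(v,v^\sharp)\in\overline{\mathcal U}$ and $(v,v^\sharp)=\lambda\mathcal T(v,v^\sharp)$ with $0\le\lambda\le1$, then $(v,v^\sharp)\in\mathcal U$.
\end{prop}

\begin{proof}
The field $u$ is bounded in $L^2W^{2,4}$ in terms of the parameters up to $B$. Hence $\rho^l=O(\varepsilon)$ in $L^\infty W^{1,4}$, and
\[
r:=\partial_t\rho+\dv(\rho\hat u)=-\dv(\rho^lz)=O(\varepsilon)\quad\text{in }L^\infty L^4 .
\]
On $\supp z$ we have $\rho=\rho^l$. Every term below that contains $z$ carries a factor $\rho$, $\sqrt\rho$ or $r$, so its coefficient is made arbitrarily small by the choice of $\varepsilon$. In particular, by \eqref{w1}, Lemma \ref{par} applies with $M'=C_R$. Writing $\partial_tf=Df-\dv(f\hat u)+f\dv\hat u$ and using \eqref{w1} again, we also have
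\begin{equation}\label{dt}
\|\partial_tf\|_{H^{-1}}\le C_R(\|Df\|_{6/5}+\|f\|_\infty),\qquad Dp(\rho)=p'(\rho)(r-\rho\dv\hat u).
\end{equation}

\emph{Step 1. The velocity.} We decompose $V=\zeta+q+V_1+V_2$, where $V_1(0)=V_2(0)=0$ and
\begin{align*}
\rho\partial_tq-Lq&=-\rho(u\cdot\nabla V+\partial_t\zeta),\\
\rho\partial_tV_1-LV_1&=\dv(\Sigma^*-\Sigma),\\
\rho\partial_tV_2-LV_2&=\rho G:=\rho^l\g-\rho(\partial_t+u\cdot\nabla)(w+z).
\end{align*}
We have $\|\zeta\|_{W^{1,4}}\le C$, and $\|\partial_t\zeta\|_2\le C_R$ by \eqref{dt}. By \eqref{ends} and local elliptic regularity, $\chi_2^+\zeta(0)$ and $\chi_2^-\zeta(\tau)$ are bounded by $C$ in $H^2$. The quotient $m/\rho^-$ is transported by $\hat u$. So $\int|m|^2/\rho^-$ is constant in time and at most $C$. Since
\[
q(0)=L^{-1}m(0)+\chi_2^+\big(Ju_0-\zeta(0)-L^{-1}m(0)\big),
\]
it follows that
\begin{equation}\label{compat}
\|q(0)\|_{H^2}+\|(\rho^{-1/2}Lq)(0)\|_2\le C .
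\end{equation}
Then \eqref{p1} gives $\|q(t)-q(0)\|_{H^{7/4}}\le C_R\tau^{1/8}(1+\|V\|_{L^\infty W^{1,4}})$.

Next let $\zeta_1=L^{-1}\dv(\Sigma-\Sigma^*)$, which vanishes at $t=0$ and $t=\tau$. By (b), \eqref{star} and \eqref{dt}, we have $\|\zeta_1\|_{W^{1,4}}\le Ch$ and $\|\partial_t\zeta_1\|_2\le C_\tau$. The first inequality in \eqref{p2} gives $\|\sqrt\rho V_1\|_2\le C_Rh$. The second, applied to $V_1-\zeta_1$ with $f=-\partial_t\zeta_1$, gives $\|V_1-\zeta_1\|_{H^{7/4}}\le C_\tau h^{1/8}$.

Finally, by \eqref{w1},
\[
\|\sqrt\rho\,G\|_{L^\infty L^2}\le C_K|\log\ell|,\qquad\|\rho G\|_{L^2H^{-1}}\le C_K\ell^{1/2}.
\]
So \eqref{p2} gives $\|V_2\|_{H^{7/4}}\le C_K\ell^{1/16}|\log\ell|$. We choose $h$ and $\ell$ so that the bounds on $\zeta_1$, $V_1-\zeta_1$ and $V_2$ are at most $\tau$. Then, with $C_3$ independent of $R$,
\[
\|V\|_{L^\infty W^{1,4}}\le C_3+C_R\tau^{1/8}(1+\|V\|_{L^\infty W^{1,4}}).
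\]
Taking $R=2C_3+2$ and $\tau$ small, we obtain $\|V\|_{L^\infty W^{1,4}}<R$.

On $\supp\chi_3^-$ we have $u^\sharp=\zeta(\tau)+L^{-1}m(\tau)$ and $q(0)=L^{-1}m(0)$. There,
\[
V(\tau)-u^\sharp=q(\tau)-q(0)+L^{-1}(m(0)-m(\tau))+V_1(\tau)+V_2(\tau).
\]
The field $L^{-1}(m(0)-m(\tau))$ is bounded in $H^2$. Its $L^2$ norm is at most $C\int_0^\tau\|m\|_2\|\hat u\|_4\le C_R\tau$. Composition with $\Phi^\sharp$ is uniformly bounded on $H^1$ and on $H^2$, hence on $H^{7/4}$. So the second component of $\mathcal T$ has norm at most $C_R\tau^{1/8}$, which is less than $\delta_0$ for small $\tau$.

\emph{Step 2. The density.} Let $\psi=\Delta^{-1}\dv(\rho V)$ and $\mathcal R_{ij}=\Delta^{-1}\partial_i\partial_j$. We apply $\Delta^{-1}\dv$ to \eqref{V} and use \eqref{special}. This gives
\begin{equation}\label{flux}
\nu\dv V=D\psi+(\sigma-\sigma^*)+E_0,
\end{equation}
where
\[
E_0=[\mathcal R_{ij},\hat u_j](\rho V_i)+\mathcal R_{ij}(\rho^lV_iz_j)+p-\langle p+\sigma-\sigma^*\rangle-\Delta^{-1}\dv(\rho G).
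\]
The commutator is at most $C_R\int|\hat u(x)-\hat u(x')|\,|x-x'|^{-N}dx'$. The second term is $O(\varepsilon)$ in $W^{1,4}$. By \eqref{w2},
\[
|E_0|\le C_R+C_K|\log\ell|\,(\Upsilon+1_{I^s}).
\]
We have $\|\psi\|_{C^{1/4}}\le C_R$. Equation \eqref{V} bounds $\partial_t(\rho V)$ by $C_R$ in $L^2H^{-1}$, so $\|\psi(t)-\psi(t')\|_2\le C_R\tau^{1/2}$. By interpolation, $\|\psi(t)-\psi(t')\|_\infty\le C_R\tau^{1/14}$. Also $\|\dv(Jv-v)\|_{L^1L^\infty}\le CB\iota^{1/4}$.

Consider a trajectory in $F^+$ on which $\rho^+>0$. It satisfies $|X(t)-X(0)|\le R\tau+C_K\Theta(t)$. We integrate $D\log\rho^+=-\dv w-\dv Jv$, using $v=\lambda V$, \eqref{flux} and Lemma \ref{kin}(iii):
\begin{align*}
\log\frac{\rho^+(t,X(t))}{\rho^+(0,X(0))}\le{}&1-\frac{\Theta^2}{C_K\ell}+C_R\tau^{1/14}+C_K\Theta^{1/4}+C_K|\log\ell|(\Theta+\ell)\\
&+\frac1\nu\int_0^t(\sigma^*-\sigma)_+\,dt'+CB\iota^{1/4},
\end{align*}
where $\Theta=\Theta(t)\le1$. There are two cases.

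If $\Theta(t)\le\ell^{1/4}$, then either $t\le t_1$ or the trajectory is slow. By (c) the integral is at most $h\tau$, and the right side is at most $2$ when $\tau$, $\ell$ and $\iota$ are small.

If $\Theta(t)>\ell^{1/4}$, the negative term is below $-\ell^{-1/2}/C_K$. The other terms add up to at most $C_K|\log\ell|$, so the right side is negative.

Hence $\rho^+\le e^2C_0$. For $\rho^-$ we integrate backward from $\tau$. The relevant quantity is then $(\sigma-\sigma^*)_+$, which is the one controlled by (c) on $F^-$. The supports of $\rho^\pm$ are disjoint, so $\rho^h\le e^2C_0<M$.

\emph{Step 3. The material derivative.} Put $\dot V=DV$, $\Xi=p(\rho)I+\Sigma$ and
\[
f=\g-D(w+z)-z\cdot\nabla(V+w+z).
\]
Then \eqref{V} reads
\begin{equation}\label{ell}
\rho\dot V-LV+\dv\Xi=\rho f .
\end{equation}
The operator $\mathcal D=\partial_t+\dv(\hat u\,\cdot)$ satisfies
\[
\mathcal D(\rho\phi)=\rho D\phi+r\phi,\qquad\mathcal D\partial_j\phi=\partial_j(D\phi+\phi\dv\hat u)-\dv(\phi\,\partial_j\hat u).
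\]
Applying it to \eqref{ell} we find
\begin{gather*}
\rho D\dot V-L\dot V=\dv\mathcal H+\rho Df+r(f-\dot V),\\
|\mathcal H|\le C|\nabla\hat u|(|\nabla V|+|\Xi|)+C|D\Xi| .
\end{gather*}
By Step 1, (b) and \eqref{dt}, $\|\mathcal H\|_2+\|\sqrt\rho f\|_4\le C_\ell$. The only terms of $Df$ not already bounded in $L^2$ are $D\hat u\cdot\nabla(w+z)$ and $z\cdot\nabla\dot V$. Since $v=\lambda V$, we have $\|D\hat u\|_2\le C_\ell+\|\dot V\|_2$. So $\|\sqrt\rho Df\|_2\le C_\ell(1+\|\nabla\dot V\|_2)$. Multiplying the equation by $\dot V$, we obtain
\begin{equation}\label{hoff}
\frac d{dt}\|\sqrt\rho\,\dot V\|_2^2+\frac1C\|\nabla\dot V\|_2^2\le C_\ell\big(1+\|\sqrt\rho\,\dot V\|_2^2\big).
\end{equation}
At $t=0$ we have $\rho\dot V=Lq$. By \eqref{compat} and Gr\"onwall's lemma,
\begin{equation}\label{Vt}
\|\dot V\|_{L^2H^1}+\|\partial_tV\|_{L^2L^4}\le C_\ell .
\end{equation}
The operator $L^{-1}\dv$ maps $L^\infty$ to $LL$, and $\Xi$ is special. So \eqref{ell} and \eqref{special} yield
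\begin{equation}\label{LL}
[V]\le C\big(\|\Xi\|_\infty+\|\rho f\|_4+\|\sqrt\rho\,\dot V\|_2^{1/4}\|\nabla\dot V\|_2^{3/4}\big).
\end{equation}
The third inequality in \eqref{K} therefore holds strictly, once $A_2$ is larger than some $C_\ell$.

On $(t_1,t_2)$ we have $w=0$, so the bound on $\sqrt\rho f$ and \eqref{hoff} hold there with $C_\tau$ in place of $C_\ell$. The field $\tilde q=V-L^{-1}\dv\Xi$ is bounded by $C_\tau$ in $H^1$ and solves
\[
\rho\partial_t\tilde q-L\tilde q=\rho\big(f-\hat u\cdot\nabla V-L^{-1}\dv\partial_t\Xi\big).
\]
Multiplying by $\partial_t\tilde q$ and using \eqref{dt}, we get $\int_{t_1}^{t_2}\|\sqrt\rho\,\dot V\|_2^2\le C_\tau$. Multiplying \eqref{hoff} by $t-t_1$ then gives $\int_{t_1}^{t_2}(t-t_1)\|\nabla\dot V\|_2^2\le C_\tau$. Since $(t-t_1)^{-3/8}$ is square integrable, \eqref{LL} and H\"older's inequality give $\int_{t_1}^{t_2}[V]\le C_\tau$. We take $A_1$ larger than this constant. It does not depend on $h$ or on the later parameters, as \eqref{order} requires.

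\emph{Step 4. The gradient of the density.} Let $C_*$ denote constants depending on the parameters up to $A_2$ and on the finitely many pairs of Proposition \ref{select}, but not on $B$. By \eqref{ell} and \eqref{Vt}, $\|V-\zeta\|_{L^2W^{2,4}}\le C_*$. Put $Y=e+\|\nabla\rho\|_{L^\infty L^4}$. We have $\zeta=\nu^{-1}\nabla\Delta^{-1}p(\rho)$. The logarithmic inequality of Beale--Kato--Majda type,
\[
\|\mathcal R_{ij}\phi\|_\infty\le C(1+\|\phi\|_\infty)\log(e+\|\nabla\phi\|_4),
\]
gives $\|\nabla\zeta\|_\infty\le C\log Y$. Hence $\int_0^\tau\|\nabla\hat u\|_\infty\le C_*+C\tau\log Y$.

The supports of $\rho^+$ and $\rho^-$ are more than $1$ apart, so
\[
\rho^\pm\nabla\dv J\zeta=\nu^{-1}\rho^\pm J\big(p'(\rho)\nabla(\rho^\pm+\rho^l)\big).
\]
Differentiating the equation of $\rho^\pm$, we obtain
\[
\Big|\frac d{dt}\|\nabla\rho^\pm\|_4\Big|\le C(1+\|\nabla\hat u\|_\infty)\|\nabla\rho^\pm\|_4+C_*(1+\|V-\zeta\|_{W^{2,4}}).
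\]
We integrate forward for $\rho^+$ and backward for $\rho^-$, and find $Y\le C_*Y^{C\tau}$. For $C\tau\le1/2$ this gives $Y\le C_*$, and then $\|V\|_{L^2W^{2,4}}\le C_*$. We take $B$ larger than this constant. All the inequalities in \eqref{K} and \eqref{U} are now strict.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{apriori} and the Leray--Schauder theorem, $\mathcal T$ has a fixed point for every small $\iota$. For this fixed point $u=w+z+JV$, and
\begin{equation}\label{match}
\begin{aligned}
(\rho,V)(0)&=(J\rho_0,Ju_0)&&\text{in }\Omega^+,\\
(\rho,V)(\tau)&=\big(J\rho^\sharp,\ u^\sharp+v^\sharp\circ(\Phi^\sharp)^{-1}\big)&&\text{in }\Omega^- .
\end{aligned}
\end{equation}

We let $\iota\to0$, keeping the parameters up to $\varepsilon$ fixed. By Steps 1--4, $(\rho,V)$ is bounded in the class \eqref{class}. The density is bounded below, because $\dv u$ is bounded in $L^1L^\infty$. Along a subsequence, $\rho$ and $V$ converge uniformly, and weakly in the spaces \eqref{class}. The pair $(\Sigma,z)$ converges in $C^\infty$, and the solutions given by Proposition \ref{term}(ii) converge in the same sense as $(\rho,V)$.

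In the limit $u=w+z+V$. By \eqref{V} and (a),
\[
\partial_t\rho+\dv(\rho u)=0,\qquad\rho(\partial_tu+u\cdot\nabla u)-Lu+\nabla p(\rho)=\rho\,b''e_1\qquad\text{in }\mathcal W .
\]
Therefore the pair
\[
\big(\rho(t,x+b(t)e_1),\ u(t,x+b(t)e_1)-b'(t)e_1\big)
\]
is a strong solution on $(0,\tau)\times\Omega$. The quantities $w$, $z$ and $b'$ vanish at $t=0$ and $t=\tau$. So by \eqref{match} this solution starts from $(\rho_0,u_0)$, and it ends at the initial state of the limiting solution from Proposition \ref{term}(ii), translated back to $\Omega$. Joining the two gives a strong solution on $(T_1-\tau,T)\times\Omega$ which goes from $(\rho_0,u_0)$ to $(\bar\rho,\bar u)(T)$. Its duration is as short as we wish.

To obtain the duration $T$ exactly, we use this result twice. We first drive $(\rho_0,u_0)$ to the stationary state $(1,0)$ in a time less than $T/2$. We then wait, and finally drive $(1,0)$ to the target during an interval of length less than $T/2$ that ends at $T$. \qed

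\section{Appendix}

\subsection{Proof of Lemma \ref{runge}}
We use the duality argument of Lax and Malgrange. By a partition of unity in time, we may assume that there is a connected, relatively open set $O\subset\Bx$ containing $\overline\omega$, with $\supp f\subset I\times O$ and $(\overline I\times\overline O)\cap F=\emptyset$. Let $\chi(x)$ be smooth, equal to $0$ near $\overline O$ and to $1$ near $\bigcup_{t\in\overline I}F(t)$. Let $\mathcal Y$ be the closure in $H^4$ of the fields $\chi L^{-1}f_1$, with $f_1$ smooth and supported in $\omega$.

Suppose that $\mathfrak l\in H^{-4}$ vanishes on $\mathcal Y$. Then $L^{-1}(\chi\mathfrak l)$ vanishes in $\omega$. It solves the homogeneous Lam\'e system in $O$, so it is analytic there and vanishes in $O$. Hence $\mathfrak l$ vanishes on $\chi L^{-1}f(t)$. By the Hahn--Banach theorem, the smooth curve $t\mapsto\chi L^{-1}f(t)$ lies in $\mathcal Y$.

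This curve can therefore be approximated in $C^2(\overline I;H^4)$ by curves $\chi L^{-1}f_1(t)$, with $f_1$ smooth and compactly supported in $I\times\omega$. We set $z'=\chi L^{-1}(f-f_1)$ and $z=(1-\chi)L^{-1}(f-f_1)$. \qed

\subsection{Proof of Lemma \ref{par}}
In this proof the constants depend on $M'$. Let $\mathfrak a(\phi)=-\int L\phi\cdot\phi$, which is equivalent to $\|\phi\|_{H^1}^2$. The continuity equation and the inequality $\|\sqrt\rho\,\phi\|_4\le C\|\sqrt\rho\,\phi\|_2^{1/4}\|\nabla\phi\|_2^{3/4}$ give
\[
\Big|\int\partial_t\rho\,|\phi|^2\Big|\le2M'\|\sqrt\rho\,\phi\|_4\|\nabla\phi\|_2\le\mathfrak a(\phi)+C\|\sqrt\rho\,\phi\|_2^2 .
\]
Multiplying the equation by $q$, we get
\begin{equation}\label{e0}
\frac d{dt}\|\sqrt\rho\,q\|_2^2+\mathfrak a(q)\le C\|\sqrt\rho\,q\|_2^2+2\int\rho f\cdot q .
\end{equation}
This proves the first inequality in \eqref{p2}.

Assume now that $f=0$. Multiplying the equation and its time derivative by $\partial_tq$, we find
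\begin{equation}\label{e1}
\frac d{dt}\mathfrak a(q)+2\|\sqrt\rho\,\partial_tq\|_2^2=0,\qquad\frac d{dt}\|\sqrt\rho\,\partial_tq\|_2^2+\mathfrak a(\partial_tq)\le C\|\sqrt\rho\,\partial_tq\|_2^2 .
\end{equation}
Also $\|q\|_{H^2}\le C\|\sqrt\rho\,\partial_tq\|_2$. The second inequality in \eqref{e1} thus gives
\[
\|q(t)\|_{H^2}+t^{-1/2}\|q(t)-q(0)\|_{H^1}\le C\|(\rho^{-1/2}Lq)(0)\|_2 ,
\]
and \eqref{p1} follows for $f=0$ by interpolation. Next we combine \eqref{e0} with the two relations \eqref{e1}, weighted by $t-t'$ and $(t-t')^2$. This bounds $(t-t')^{1/2}\|q(t)\|_{H^1}+(t-t')\|q(t)\|_{H^2}$ by $C\|(\sqrt\rho\,q)(t')\|_2$. By interpolation,
\[
\|q(t)\|_{H^{7/4}}\le C(t-t')^{-7/8}\|(\sqrt\rho\,q)(t')\|_2 .
\]

For general $f$, Duhamel's formula now gives \eqref{p1}. If $q(0)=0$, we start that formula at the time $\max(t-\varsigma,0)$ and obtain, for every $\varsigma>0$,
\[
\|q(t)\|_{H^{7/4}}\le C\varsigma^{-7/8}\|\sqrt\rho\,q\|_{L^\infty L^2}+C\varsigma^{1/8}\mathsf F .
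\]
Optimizing in $\varsigma$ gives the second inequality in \eqref{p2}. \qed

\end{document}
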